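# Beyond the linear programming exponent in Wiener's problem and in sphere packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Wiener's constant for the Euclidean ball is at most $2^{-\eta_0n}(2e/\pi)^{n/2}$ in all large dimensions $n$, where $\eta_0>0$ is absolute. This is exponentially smaller than the best bound that the Delsarte–Cohn–Elkies linear program can give. The same proof lowers the best known exponent for the density of sphere packings.

## 1. Known results and new results

Let $B_R\subset\mathbb R^n$ be the closed ball of radius $R$ about the origin. For $0<\delta<1/2$, Wiener's constant is
$$W_n(B_\delta)=\sup_f\frac{\int_{\mathbb T^n}|f|^2}{|B_\delta|^{-1}\int_{B_\delta}|f|^2},$$
where $f\in L^1(\mathbb T^n)\setminus\{0\}$ has nonnegative Fourier coefficients.

Let $\Delta_n$ be the maximal sphere packing density in $\mathbb R^n$. Its linear programming bound [CE, G] is $\mathrm{LP}_n=|B_{1/2}|\inf h(0)/\hat h(0)$. The infimum is over real Schwartz functions with $\hat h\ge0$, $\hat h(0)>0$, and $h\le0$ outside $B_1$.

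Extending work of Wiener and Shapiro, Hlawka [H] proved $W_n(B_\delta)\le2^n$. Gorbachev and Tikhonov [GT] proved $W_n(B_\delta)\le2^n\mathrm{LP}_n$. Together with [KL, CZ], this gave their main theorem,
$$W_n(B_\delta)\le2^{(0.401\ldots+o(1))n}.$$
In 2026, OpenAI [O, Chapter 1] proved that $\mathrm{LP}_n^{1/n}\to\sqrt{e/(2\pi)}$, as conjectured in [A]. Hence
$$W_n(B_\delta)\le2^{(\alpha_*+o(1))n},\qquad \Delta_n\le2^{(\alpha_*-1+o(1))n},\qquad \alpha_*=\tfrac12\log_2\frac{2e}{\pi}=0.39559\ldots$$
To my knowledge these are the best known exponents. By [O], no choice of $h$ improves them. Packing bounds below $\mathrm{LP}_n$ are known in various small dimensions; see [CLS] and, for lattices, [Z].

We improve both exponents.

**Theorem 1.** *There are absolute constants $\eta_0>0$ and $n_0$ such that, for all $n\ge n_0$ and all $\delta\in(0,1/2)$,*
$$W_n(B_\delta)\le2^{(\alpha_*-\eta_0)n}\qquad\text{and}\qquad\Delta_n\le2^{(\alpha_*-1-\eta_0)n}.$$

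In view of [O], the inequalities $W_n(B_\delta)\le 2^n\mathrm{LP}_n$ and $\Delta_n\le \mathrm{LP}_n$ therefore lose an exponential factor in every sufficiently large dimension. The constant $\eta_0$ given by the proof is very small, and I have not computed it.

Theorem 1 follows from a statement about measures. Let $a$ be a finite positive measure on $\mathbb R^n$, let $\tilde a$ be its reflection in the origin, and put
$$\mu=a*\tilde a,\qquad d\nu=|\hat a(\xi)|^2\,d\xi .$$

**Theorem 2.** *There are absolute constants $r>0$ and $D>1$ with $Dr<1/\pi$ such that, for all large $n$ and every $a$,*
$$\mu(B_1)\le D^n\,\nu(B_{r\sqrt n})\qquad\text{and}\qquad\nu(B_1)\le D^n\,\mu(B_{r\sqrt n}).$$

**Method.** The linear program uses only $\mu\ge0$ and $\nu\ge0$. We use $a\ge0$ to prove exponential cancellation when $\mu$ is integrated against a wide Gaussian times $e^{i\pi c|x|^2}$, for $0<|c|<1$ (Proposition 3). The model case is a lattice on which this phase is identically $1$. Such a lattice has at most $|c|^{n/2}$ points per unit volume.

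We then construct auxiliary functions from such Gaussians, with $c=\tanh(\pi y/2)$ and $y\in\mathbb R$. Since $|c|<1$, we can allow them an oscillating part that violates the sign conditions of the linear program.

Several ideas are borrowed. Section 3 applies Hölder's inequality twice, as in Vinogradov's method, and then a Gaussian form of the Bombieri–Iwaniec double large sieve [BI]. It was suggested by the theta-sum estimates of Bentkus and Götze [BG]. Contour integrals of complex Gaussians come from [V, RV]. The use of saddle points in a strip to reach the radius $\sqrt n/\pi$ is inspired by the Mellin construction in [O]. No result of [O] is used in the proofs.

## 2. Notation, and deduction of Theorem 1

Write $\lambda=n/2$, $e(t)=e^{2\pi it}$ and $\hat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$. Put
$$g_s(x)=s^{-\lambda}e^{-\pi|x|^2/s},$$
so that $\hat g_s(\xi)=e^{-\pi s|\xi|^2}$ and $g_s*g_t=g_{s+t}$. The total mass of a positive measure $P$ is $|P|$. Thresholds for "large $n$" may depend on previously fixed parameters, but never on $a$.

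If $F$ is even and continuous and $F,\hat F\in L^1$, then
$$\int F\,d\mu=\int\hat F\,d\nu,\qquad\int F\,d\nu=\int\hat F\,d\mu.\tag{1}$$
Set $\theta=\int g_1\,d\mu$. Positivity of $\nu$ and of $\mu$ gives, respectively,
$$\int g_s\,d\mu\le\theta\quad(s\ge1),\qquad s^\lambda\int g_s\,d\mu\le\theta\quad(s\le1).\tag{2}$$

**Theorem 2 implies Theorem 1.** Let $R=r\sqrt n$, and define $\eta_0>0$ by $2^{-\eta_0}=\pi Dr$. Since $\Gamma(\lambda+1)\ge(\lambda/e)^\lambda$,
$$D^n|B_R|\le D^n(2\pi er^2)^{n/2}=2^{(\alpha_*-\eta_0)n}.$$

In Wiener's problem we may assume $\int_{B_\delta}|f|^2<\infty$. Then $f\in L^2(\mathbb T^n)$ by Hlawka's inequality. Truncating the Fourier series, we may assume that $f$ is a trigonometric polynomial. Let $a$ have mass $\hat f_k$ at $-\delta k/R$ for each $k\in\mathbb Z^n$. Then $\hat a(\xi)=f(\delta\xi/R)$, and
$$\int_{\mathbb T^n}|f|^2=\mu(\{0\})\le D^n\nu(B_R)=D^n|B_R|\cdot\frac1{|B_\delta|}\int_{B_\delta}|f|^2.$$

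For packings, let $a$ be the counting measure of $N$ points in $[-L,L]^n$ with mutual distances greater than $R$. Then $\mu(B_R)=N$. Fix a Schwartz function $h\ge0$ with $\int h=1$ and $\operatorname{supp}\hat h\subset B_1$. As $L\to\infty$, all but a fraction $o(1)$ of the mass of $a*h$ lies in $[-L-\sqrt L,L+\sqrt L]^n$. By Cauchy–Schwarz,
$$D^nN\ge\nu(B_1)\ge\|a*h\|_2^2\ge(1-o(1))N^2(2L)^{-n}.$$
Thus $\Delta_n\le D^n|B_{R/2}|=2^{-n}D^n|B_R|$. ∎

## 3. Cancellation against a quadratic phase

**Proposition 3.** *Let $0<c_0\le c_1<1$. There is $\kappa>0$ such that, for all $n$, all $a$, all $V\ge3$ and all real $c$ with $c_0\le|c|\le c_1$,*
$$\Big|\int e^{i\pi c|x|^2}g_V(x)\,d\mu(x)\Big|\le4e^{-\kappa\lambda}\,\theta .$$

By conjugation we may assume $c>0$. For finite positive measures $P,Q$, define the symmetric quantity
$$\mathcal B(Q,P)=\sup_{|\psi_1|,|\psi_2|\le1}\Big|\iint\psi_1(x)\psi_2(y)e(-cx\cdot y)\,dQ(x)\,dP(y)\Big|=\sup_{|\psi|\le1}\int|\widehat{\psi P}(cx)|\,dQ(x).$$

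Fix $T>0$ and a finite positive measure $P$. Let $P_j=(P*\tilde P)^{*j}$, with $P_0$ the unit mass at $0$. For $j\ge1$ put
$$T_j=T\Big(1-\frac1{4j}\Big),\qquad A_j=\frac1{2jT},\qquad P_j^\flat=\frac{g_{T_j}}{g_T}\,P,\qquad P_j^\sharp=2^\lambda e^{-\pi A_j|x|^2}P_j.$$

**Lemma 4 (Hölder step).** *For every finite positive $Q$,*
$$\mathcal B(Q,P_j^\flat)^{2j}\le|Q|^{2j-1}\mathcal B(Q,P_j^\sharp).$$

*Proof.* Let $|\psi|\le1$, $\Phi=\widehat{\psi P}$ and $b=1/((4j-1)T)$. Then $\widehat{\psi P_j^\flat}=(T/T_j)^\lambda\,\Phi*g_b$. For $q=2j/(2j-1)$ we have $q/b-(q-1)/A_j=4jT$, and therefore
$$\Big(\int g_b^{\,q}\,g_{A_j}^{1-q}\Big)^{2j-1}=2^\lambda(T_j/T)^{2j\lambda}.$$
Hölder's inequality gives the pointwise bound
$$|\widehat{\psi P_j^\flat}|^{2j}\le2^\lambda\,|\Phi|^{2j}*g_{A_j}.$$
The right side is the Fourier transform of a complex measure whose variation is at most $P_j^\sharp$. Evaluate at $cx$, integrate against $Q$, and apply Hölder's inequality in $x$. ∎

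**Lemma 5 (double large sieve).** *Let $A,A'>0$ and $d=c^2+AA'$. For finite positive $Q,Q'$,*
$$\mathcal B\big(e^{-\pi A|x|^2}Q,\;e^{-\pi A'|x|^2}Q'\big)\le c^{-\lambda}\,\|Q*g_{A'/d}\|_2\,\|Q'*g_{A/d}\|_2.$$

*Proof.* Gaussian integration gives
$$\iint g_{A'/d}(u-x)\,g_{A/d}(w-y)\,e\big(-\tfrac dc\,u\cdot w\big)\,du\,dw=\Big(\frac{c^2}d\Big)^\lambda e^{-\pi A|x|^2-\pi A'|y|^2}e(-cx\cdot y).$$
Integrate against $\psi_1Q\otimes\psi_2Q'$. By Plancherel, the bilinear form with kernel $e(-\frac dc u\cdot w)$ has norm $(c/d)^\lambda$ on $L^2\times L^2$. ∎

To estimate these norms, define
$$I_j(u)=\int|\hat P(\xi)|^{2j}e^{-\pi u|\xi|^2}d\xi=\int g_u\,dP_j,\qquad K_s=\int\frac{(P*g_s)^2}{g_{T+s}}\,dx.$$
We assume that every $K_s$ is finite, as it will be in the application.

**Lemma 6.** *For $j\ge0$, $s>0$ and $u\ge T+s$,*
$$I_{j+1}\Big(2s+\frac{(u-T-s)^2}{u}\Big)\le K_s\,I_j(u).\tag{3}$$
*Consequently, there is an absolute sequence $\omega_j\to1$ such that*
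$$I_j(u)\le K_{T/2}^{\,j}\Big(\frac{\omega_j}{u+2jT}\Big)^\lambda\qquad(j\ge1,\ u\ge T).\tag{4}$$

*Proof.* Put $T'=T+s$, $b=u-T'$, $f=P*g_s$, $q=|\hat P|^{2j}$ and $w=\hat f\,e^{-\pi b^2|\xi|^2/u}$. The left side of (3) is $I=\int\hat f\,\bar w\,q$. Plancherel and Cauchy–Schwarz give
$$I^2\le K_s\int g_{T'}\,|(wq)^\vee|^2\le K_s\iint|w(\xi)w(\xi')|\,q(\xi)q(\xi')\,e^{-\pi T'|\xi-\xi'|^2}d\xi\,d\xi'.$$
We use the inequality
$$2|w(\xi)w(\xi')|\le|w(\xi)|^2e^{\pi b(|\xi|^2-|\xi'|^2)}+|w(\xi')|^2e^{\pi b(|\xi'|^2-|\xi|^2)}$$
and the identity
$$b|\xi'|^2-b|\xi|^2+T'|\xi-\xi'|^2=u\,|\xi'-T'\xi/u|^2-b^2|\xi|^2/u.$$
Since $P_j\ge0$, for every $z\in\mathbb R^n$ we have
$$\int q(\xi')e^{-\pi u|\xi'-z|^2}d\xi'=\int g_u(x)e(-z\cdot x)\,dP_j(x)\le I_j(u).$$
By symmetry in $\xi,\xi'$, these facts give
$$I^2\le K_sI_j(u)\int|w|^2q\,e^{\pi b^2|\xi|^2/u}\,d\xi=K_sI_j(u)\,I.$$
This proves (3).

For $s=T/2$, the argument on the left of (3) is $u-2T+9T^2/(4u)$. This is an increasing bijection from $[3T/2,\infty)$ onto $[T,\infty)$. Given $u_0\ge T$, let $u_1,u_2,\dots$ be its successive preimages. Iterating (3) gives
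$$I_j(u_0)\le K_{T/2}^{\,j}I_0(u_j)=K_{T/2}^{\,j}u_j^{-\lambda}.$$
We have $u_i-u_{i-1}=2T-9T^2/(4u_i)\ge T/2$, so $u_i\ge(i+2)T/2$. Substituting this back gives $u_j\ge u_0+2jT-5T\log(j+1)$. Hence (4) holds with
$$\omega_j^{-1}=\max\Big(\frac14,\;1-\frac{5\log(j+1)}{2j}\Big).\qquad∎$$

**Proof of Proposition 3.** We will choose integers $k>l$ depending only on $c_0,c_1$. Define $T$ by $T_k+T_l=V$, so that $T\ge3/2$. For $p\in\mathbb R^n$, let $P=P^{(p)}$ be the translate of $a$ by $-p$, multiplied by $g_T$.

We have $\int g_{T_l}(x-p)g_{T_k}(y-p)\,dp=g_V(x-y)$. Expanding $|x-y|^2$ in the phase therefore gives
$$\Big|\int e^{i\pi c|x|^2}g_V\,d\mu\Big|\le\int\mathcal B(P_l^\flat,P_k^\flat)\,dp.\tag{5}$$

Write $\sigma(s)=2sT/(s+T)$. Completing the square,
$$(P*g_s)(z)=g_{T+s}(z)\,(a*g_{\sigma(s)/2})\Big(p+\frac{Tz}{T+s}\Big).$$
Thus $K_s<\infty$, and
$$\int K_s\,dp=\|a*g_{\sigma(s)/2}\|_2^2=\int g_{\sigma(s)}\,d\mu.$$
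Similarly, $\int|P_l^\flat|^2dp=\int g_{2T_l}\,d\mu$.

Put $d=c^2+A_kA_l$, $s_k=A_l/d$ and $s_l=A_k/d$. As $l\to\infty$, we have $s_k,s_l\to0$ and $d/c^2\to1$, uniformly in $k>l$, $T\ge3/2$ and $c\ge c_0$. Take $l$ large enough that $\sigma(s_k),\sigma(s_l)\le1$, and set
$$\mathcal M=\mathcal M(p)=|P_l^\flat|^2+K_{T/2}+\sigma(s_k)^\lambda K_{s_k}+\sigma(s_l)^\lambda K_{s_l}.$$
Since $2T_l\ge1$ and $\sigma(T/2)=2T/3\ge1$, (2) gives
$$\int\mathcal M\,dp\le4\theta.\tag{6}$$

By (4),
$$|P_k^\sharp|=(4kT)^\lambda I_k(2kT)\le\mathcal M^k\omega_k^\lambda.$$
For $j\in\{k,l\}$, apply (3) with $u=T+s_j$, and then (4). This gives
$$\|P_j*g_{s_j}\|_2^2=I_{2j}(2s_j)\le K_{s_j}I_{2j-1}(T+s_j)\le\mathcal M^{2j}\Big(\frac{\omega_j'A_j}{4s_j}\Big)^\lambda,$$
where $\omega_j'=\omega_{2j-1}\,(1+s_j/T)\,\frac{4j}{4j-1}$. Since $A_kA_l/(s_ks_l)=d^2$, Lemma 5 yields
$$\mathcal B(P_k^\sharp,P_l^\sharp)\le\mathcal M^{k+l}\Big(\sqrt{\omega_k'\omega_l'}\;\frac dc\Big)^\lambda.$$

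The quantity in parentheses tends to $c$ as $l\to\infty$, with the same uniformity. Fix $l$ so that it is at most $c_1^{2/3}$. Then fix $k>l$ so that $\omega_k^{2l-1}\le c_1^{-1/3}$. Applying Lemma 4 first with $j=k$ and then with $j=l$, we obtain
$$\mathcal B(P_l^\flat,P_k^\flat)^{4kl}\le|P_l^\flat|^{2l(2k-1)}\,|P_k^\sharp|^{2l-1}\,\mathcal B(P_k^\sharp,P_l^\sharp)\le\mathcal M^{4kl}c_1^{\lambda/3}.$$
Now (5) and (6) prove the proposition with $\kappa=\log(1/c_1)/(12kl)$. ∎

## 4. Contour integrals of Gaussians

From now on write $\zeta=t+iy$, and put
$$v=v(x)=\pi|x|^2/\lambda,\qquad\Omega_s=\{x:v(x)\le s\},\qquad v_*=2/\pi.$$
Thus $\Omega_{v_*}=B_{\sqrt n/\pi}$.

### 4.1. A family closed under the Fourier transform

On $-1<\operatorname{Re}\zeta<2$ define
$$\tau(\zeta)=\frac{\zeta}{1-\zeta}\cot\frac{\pi\zeta}2,\qquad\rho(\zeta)=\frac\zeta{\tau(\zeta)},\qquad\chi(\zeta)=\int_0^\zeta\rho\,\tau'.$$
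The function $\tau$ is holomorphic and zero-free there, and positive on the real interval. It satisfies
$$\tau(1-\zeta)=\frac1{\tau(\zeta)},\qquad\frac{\tau'}\tau=\frac1{\zeta(1-\zeta)}-\frac\pi{\sin\pi\zeta}.$$
Differentiating and comparing values at $\zeta=1/2$ shows that
$$\chi(1-\zeta)=\chi(\zeta)-\log\tau(\zeta).\tag{7}$$
On the strip $\Sigma=\{-\frac12\le t\le\frac32\}$, the functions $\tau,\tau',\chi'$ are bounded. We record the values
$$\tau(0)=\tau'(0)=\tfrac2\pi,\qquad\tau(1)=\tau'(1)=\tfrac\pi2,\qquad\chi(1)=\log\tfrac\pi2,$$
$$\rho(0)=0,\qquad\rho'(0)=\tfrac\pi2,\qquad\rho(1)=v_*,\qquad\rho'(1)=0.$$

Define
$$G_\zeta(x)=\exp\big(\lambda[\chi(\zeta)-v(x)\tau(\zeta)]\big).$$
Let $c(y)=\tanh(\pi y/2)$ and $V(y)=y/c(y)$. The function $V$ increases with $|y|$, from $V(0)=v_*$. We have
$$\tau(1+iy)=\frac{1+iy}{V(y)}=\frac1{V(y)}+ic(y).$$
It follows that $\frac d{dy}\operatorname{Re}\chi(1+iy)=-V'/V$, and so $\operatorname{Re}\chi(1+iy)=-\log V(y)$. Therefore
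$$G_{1+iy}(x)=e^{i\lambda\operatorname{Im}\chi(1+iy)}\,e^{-i\pi c(y)|x|^2}\,g_{V(y)}(x).\tag{8}$$
By (7), $\widehat{G_{1+iy}}=G_{-iy}$.

Let $w$ be entire and real on $\mathbb R$, with Gaussian decay in $y$ on $\Sigma$. Put
$$F_w(x)=\frac1{2\pi}\int_{\mathbb R}G_{t+iy}(x)\,w(t+iy)\,dy.$$
By Cauchy's theorem this does not depend on $t\in[-\frac12,\frac32]$. Taking $t=1$ shows that $F_w$ is real, radial, continuous and integrable, and that
$$\widehat{F_w}=F_{w^*},\qquad\text{where }w^*(\zeta)=w(1-\zeta).\tag{9}$$

**Lemma 7.** *We have $\tau'>0$ on $[0,1]$ and $\rho'>0$ on $[0,1)$. For each $t\in[0,1]$, the even function*
$$y\mapsto\operatorname{Re}\,[\chi(t+iy)-\rho(t)\tau(t+iy)]$$
*is strictly decreasing for $y\ge0$.*

*Proof.* The first claim follows from $\sin\pi t>\pi t(1-t)$ on $(0,1)$ and the endpoint values. The partial fraction expansion of the cotangent gives
$$\rho(\zeta)-\rho(t)=\frac{16}\pi\sum_{j\ge1}j^2\Big(\frac1{4j^2-(1-t)^2}-\frac1{4j^2-(1-\zeta)^2}\Big).$$
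Differentiating in $\zeta$ gives the second claim. Moreover,
$$4j^2-(1-\zeta)^2=4j^2-(1-t)^2+y^2+2i(1-t)y.$$
So for $y>0$ and $t\in[0,1]$, the number $\rho(\zeta)-\rho(t)$ has positive real part and nonnegative imaginary part.

The $y$-derivative of the function in the lemma is $-\operatorname{Im}[\tau'(\zeta)(\rho(\zeta)-\rho(t))]$. It therefore suffices to show that
$$\operatorname{Re}\tau'=\partial_y\operatorname{Im}\tau\qquad\text{and}\qquad\operatorname{Im}\tau'=-\partial_y\operatorname{Re}\tau$$
are positive for $0\le t\le1$, $y>0$. Both are bounded and harmonic, and nonnegative at $y=0$. By the maximum principle, we need only check the two vertical sides.

On $t=1$, positivity follows from $c'>0$ and $V'>0$. On $t=0$ we have $\tau(iy)=V(y)(1+iy)/(1+y^2)$. The logarithmic derivatives of its imaginary and real parts are, respectively,
$$\frac2{y(1+y^2)}-\frac\pi{\sinh\pi y}\qquad\text{and}\qquad\frac{1-y^2}{y(1+y^2)}-\frac\pi{\sinh\pi y}.$$
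The product formula gives $1+y^2\le\frac{\sinh\pi y}{\pi y}\le e^{\pi^2y^2/6}$, so the first expression is positive. The second is clearly negative for $y\ge1$. It is negative for $y<1$ because $e^{\pi^2y^2/6}<e^{2y^2}\le\frac{1+y^2}{1-y^2}$. ∎

Define
$$\ell(v)=\min_{0\le t\le1}[\chi(t)-v\tau(t)],\qquad E(x)=\exp\big(\lambda\,\ell(\min(v(x),v_*))\big).$$
For $0\le v\le v_*$, the minimum is attained where $\rho(t)=v$. The function $\ell$ is concave and decreasing, with $\ell(0)=0$ and $\ell(v_*)=-\log(ev_*)\ge-v_*$. Hence $E$ is radially nonincreasing, and
$$g_1\le E\le1.\tag{10}$$

### 4.2. The inner region

Call an entire function $\phi$ *admissible* if it is real on $\mathbb R$, nonnegative on $[0,1]$, and satisfies
$$\phi(1)=\phi'(1)=0<\phi''(1),\qquad\phi'(0)\le0,\qquad\sup_\Sigma\,(\operatorname{Re}\phi+y^2)<\infty.$$
For $\varepsilon>0$ and $\beta\ge0$ put
$$\Psi=\varepsilon\phi+\beta\zeta(1-\zeta),\qquad h_v=\chi-v\tau+\Psi,\qquad U=\rho+\Psi'/\tau'.$$
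Near $[0,1]$ we then have $h_v'=\tau'\,(U-v)$.

**Lemma 8.** *Let $\phi$ be admissible. For every sufficiently small $\varepsilon>0$ there is $b\in(0,\frac14)$ such that the following hold with $J=[-b,1+b]$, $L_\beta(v)=\min_Jh_v$, and any fixed $\beta\in[0,b]$.*

*(i) On $J$ we have $0<\tau\le2$, $\tau'>0$ and $U'>0$.*

*(ii) Let $p$ be a fixed real polynomial. As $n\to\infty$, uniformly over $t\in J$ and $x$ with $v=v(x)=U(t)$,*
$$F_{pe^{\lambda\Psi}}(x)=\frac{p(t)+o(1)}{\sqrt{2\pi\lambda\,h_v''(t)}}\;e^{\lambda L_\beta(v)}.$$
*Here $L_\beta(v)=h_v(t)$, and $h_v''(t)$ lies between two positive constants.*

*(iii) If $\beta=0$, then $U(0)\le0$, $U(1)=v_*$, and $L_0\ge\ell$ on $[0,v_*]$.*

*The conclusions remain true if $b$ is decreased.*

*Proof.* For real $t$ near $[0,1]$, let
$$Q(t,y)=y^{-2}\operatorname{Re}\,[h_{U(t)}(t+iy)-h_{U(t)}(t)].$$
This extends continuously to $y=0$, with value $-\frac12h_{U(t)}''(t)=-\frac12\tau'(t)U'(t)$. We can write $Q=Q_0+\varepsilon Q_1+\beta Q_2$, with each $Q_i$ continuous and independent of $\varepsilon,\beta$. As $|y|\to\infty$, uniformly in $t$,
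$$Q_0\to0,\qquad\limsup Q_1\le-1,\qquad Q_2\to1.\tag{11}$$

By Lemma 7, $Q_0<0$ on $[0,1]\times\mathbb R$ except at $(1,0)$, where it vanishes. At that point $Q_1=-\phi''(1)/2<0$. So the subset of $[0,1]\times\mathbb R$ where $Q_1\ge0$ is compact, and $Q_0$ is negative on it. Thus $Q_0+\varepsilon Q_1<0$ on $[0,1]\times\mathbb R$ for all small $\varepsilon>0$.

Fix such an $\varepsilon$. By (11) and compactness, for all small $b>0$,
$$Q(t,y)\le-b\qquad(t\in J,\ y\in\mathbb R,\ 0\le\beta\le b).$$
Shrink $b$ so that $0<\tau\le2$ and $\tau'>0$ on $J$. Taking $y=0$ gives (i) and $h_{U(t)}''(t)\ge2b$. Since $h_v'=\tau'(U-v)$, the minimum of $h_{U(t)}$ on $J$ is attained at $t$.

For (ii), integrate along $\operatorname{Re}\zeta=t$ and substitute $y=z/\sqrt\lambda$. For fixed $z$,
$$\lambda[h_v(t+iy)-h_v(t)]=-\tfrac12h_v''(t)z^2+o(1)$$
uniformly in $t$. The real part of the left side is always at most $-bz^2$. Dominated convergence gives (ii).

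The first two claims of (iii) are immediate. They show that for $v\in[0,v_*]$ the minimum of $h_v$ is attained in $[0,1]$, where $\phi\ge0$. This gives the third. ∎

### 4.3. The outer region

**Lemma 9.** *Let $\alpha>0$ and $v_2>v_*$. There is $\gamma>0$ such that, for large $n$, the function*
$$\int_{\mathbb R}(2+|y|)\,e^{-\alpha\lambda y^2}\,|G_{1+iy}(x)|\,dy$$
*is bounded outside $\Omega_{v_2}$ by a nonnegative radially nonincreasing function of total integral at most $e^{-\gamma\lambda}$.*

*Proof.* By (8), $|G_{1+iy}|=g_{V(y)}$. Choose $y_0>0$ with $V(y_0)<v_2$. The range $|y|>y_0$ contributes a mixture of Gaussians of exponentially small total mass. For $|y|\le y_0$, put $q=v_2/V(y)\ge v_2/V(y_0)>1$. Outside $\Omega_{v_2}$ we have
$$g_{V(y)}\le(qe^{1-q})^\lambda g_{v_2},$$
and $qe^{1-q}$ is bounded above by a constant less than $1$. ∎

## 5. Control of large balls

Put
$$M_s=\sup_{u\ge s}\frac{(\mu+\nu)(\Omega_u)}{|\Omega_u|},\qquad N_s=\int_{\Omega_s}E\,d(\mu+\nu).$$
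These are finite, since $\mu$ is finite and $\nu$ has bounded density. If $f\ge0$ is radially nonincreasing, the layer-cake formula gives
$$\int_{\mathbb R^n\setminus\Omega_s}f\,d(\mu+\nu)\le M_s\int f\,dx.\tag{12}$$

**Lemma 10.** *Fix a sufficiently small $\eta>0$, and let $s=e^{2\eta}v_*$. For large $n$,*
$$M_s+\theta\le3e^{2\eta\lambda}N_s.$$

*Proof.* Let $H=F_w$ with $w=e^{\lambda\eta(\zeta-1)^2}$. Apply Lemma 8 with $\phi=(\zeta-1)^2$, $\varepsilon=\eta$, $\beta=0$ and $p=1$. For some fixed $v'>v_*$ and all large $n$, we get $H>0$ on $\Omega_{v'}$. On $\Omega_{v_*}$, part (iii) and Stirling's formula give
$$H\ge\lambda^{-1}(ev_*)^{-\lambda}\ge\lambda^{-2}|\Omega_{v_*}|^{-1}.$$
For $u\ge e^{2\eta}$, let $H_u(x)=u^{-\lambda}H(x/\sqrt u)$. By Lemma 9 and (12), there is $\gamma'>0$, independent of $u$, such that
$$\int H_u\,d(\mu+\nu)\ge\lambda^{-2}\,\frac{(\mu+\nu)(\Omega_{uv_*})}{|\Omega_{uv_*}|}-e^{-\gamma'\lambda}M_s.\tag{13}$$

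By (1), the left side equals $\int\hat H(\sqrt u\,x)\,d(\mu+\nu)$. Here $\hat H=F_{w^*}$, and
$$|w^*(t+iy)|\le e^{\eta\lambda}e^{-\eta\lambda y^2}\qquad(0\le t\le1).$$
We bound $\hat H$ in two ways.

First, given $x$, choose $t\in[0,1]$ with $\rho(t)=\min(v(x),v_*)$. Then $|G_{t+iy}(x)|\le E(x)$. For $v\le v_*$ this is Lemma 7, and for $v>v_*$ it follows because $|G_{1+iy}|$ is radially decreasing. So $|\hat H|\le e^{\eta\lambda}E$ for large $n$, and hence $|\hat H(\sqrt u\,x)|\le e^{\eta\lambda}E(x)$.

Second, taking $t=1$ bounds $|\hat H(\sqrt u\,x)|$ by a radially decreasing function of integral at most $u^{-\lambda}e^{\eta\lambda}\le e^{-\eta\lambda}$.

Use the first bound on $\Omega_s$, and the second with (12) outside it. Taking the supremum over $u$ in (13) gives
$$\lambda^{-2}M_s\le e^{\eta\lambda}N_s+(e^{-\eta\lambda}+e^{-\gamma'\lambda})M_s.$$
Thus $M_s\le e^{2\eta\lambda}N_s$ for large $n$. Finally, $\theta\le N_s+M_s$ by (10) and (12). ∎

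## 6. Proof of Theorem 2

The main parameters are fixed in the order $\phi,\kappa,\varepsilon,v_2,\gamma,\eta,\beta$. Only then is $n$ taken large.

### Step 1. The auxiliary functions

For a small $\alpha>0$, let
$$\phi(\zeta)=\sin(\pi\zeta)\,e^{\alpha\zeta^2(1-\zeta^2)}-\pi\zeta(1-\zeta).$$
Both $\phi$ and $\phi'$ vanish at $0$ and at $1$. Also $\phi''(0)=2\pi$, $\phi''(1)=2\pi+4\pi\alpha$, and $\phi\ge0$ on $[0,1]$. The first term of $\phi$ tends to $0$ as $|y|\to\infty$ in $\Sigma$. Hence $\phi$ and $\phi^*$ are both admissible.

On the lines $t=0$ and $t=1$, $\sin\pi\zeta$ is purely imaginary. So
$$\operatorname{Re}\phi^*(1+iy)=\operatorname{Re}\phi(-iy)=-\pi y^2\qquad(y\in\mathbb R),\tag{14}$$
and $\operatorname{Re}\phi(1+iy)=-\pi y^2+O(\alpha y^2)$ for $|y|\le3$. We can therefore fix $\alpha$, and then $y_1>3$, so that
$$\operatorname{Re}\phi(1+iy)\le-y^2\qquad\text{for }y\notin Y:=\{3\le|y|\le y_1\}.\tag{15}$$

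The exceptional set $Y$ is handled by Proposition 3. For $y\in Y$ we have $V(y)\ge3$ and $0<c(3)\le|c(y)|\le c(y_1)<1$. Moreover, $|G_{1+iy}|\le3^{-\lambda}\le(e/3)^\lambda g_1$ on $\Omega_1$. By (8) and Proposition 3, there is $\kappa\in(0,\log(3/e)]$ such that
$$\Big|\int_{\mathbb R^n\setminus\Omega_u}G_{1+iy}\,d\mu\Big|\le5e^{-\kappa\lambda}\theta\qquad(y\in Y,\ u\le1).\tag{16}$$

Fix $\varepsilon>0$ so small that Lemma 8 applies to both $\phi$ and $\phi^*$, with a common $b$, and that
$$\varepsilon\max_{y\in Y}\big(|\phi(1+iy)|+y^2\big)\le\frac\kappa2,\qquad\varepsilon\max\big(\phi''(0),\phi''(1)\big)\le\frac18.\tag{17}$$
The two resulting phases are $\Psi=\varepsilon\phi+\beta\zeta(1-\zeta)$ and $\Psi^*$. Each has its own $U$ and $L_\beta$, and every statement below about $U$ or $L_\beta$ applies to both. Since $U(1+b)>v_*$ at $\beta=0$, we can fix $v_2\in(v_*,1)$ with $v_2<U(1+b)$ for all small $\beta$.

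Let $(m,m')$ be either $(\mu,\nu)$ or $(\nu,\mu)$. Define $p_\mu,p_\nu$ by
$$p_m(\zeta)=1+2\beta-\zeta,\qquad p_{m'}(\zeta)=\zeta+2\beta,$$
so that $p_\nu=p_\mu^*$. Let $f_\mu=F_w$ with $w=p_\mu e^{\lambda\Psi}$, and let $f_\nu=F_{w^*}$. By (1) and (9),
$$\int f_m\,dm=\int f_{m'}\,dm'.\tag{18}$$

### Step 2. The outer region

Assume $0<\beta\le\min(\varepsilon/2,b/3)$, and represent both functions on the line $t=1$. By (14) and (15), their weights have modulus at most $(2+|y|)e^{-\varepsilon\lambda y^2/2}$, except for the weight of $f_\mu$ on $Y$. By (17), that weight has modulus at most $(2+|y|)e^{\kappa\lambda/2}$ on $Y$.

Apply (16) to this exceptional part, and Lemma 9 with (12) to everything else. We obtain $\gamma>0$, **independent of $\beta$**, such that for large $n$,
$$\mathcal E:=\Big|\int_{\mathbb R^n\setminus\Omega_{v_2}}f_\mu\,d\mu\Big|+\Big|\int_{\mathbb R^n\setminus\Omega_{v_2}}f_\nu\,d\nu\Big|\le e^{-\gamma\lambda}(M_{v_2}+\theta).$$
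Fix $\eta>0$ so small that Lemma 10 applies and $s=e^{2\eta}v_*$ satisfies
$$s\le v_2,\qquad2\eta+2(s-v_*)\le\gamma/2.$$
Since $M_{v_2}\le M_s$, we get
$$\mathcal E\le3e^{(2\eta-\gamma)\lambda}N_s.\tag{19}$$

### Step 3. The inner region

Let $\phi_0$ denote $\phi$ or $\phi^*$, according to the phase. As $\beta\to0$, the values recorded in §4.1 give
$$U(-\beta)=-\tfrac\pi2\,\varepsilon\phi_0''(0)\,\beta+O(\beta^2),\qquad U(0)=\tfrac\pi2\beta,$$
$$U(1+3\beta)=v_*\big[1-(1-3\varepsilon\phi_0''(1))\beta\big]+O(\beta^2).$$
Put $v_1=v_*(1-\beta/2)$. By (17), for small $\beta>0$,
$$U(-\beta)<0<U(0),\qquad U(1+3\beta)<v_1.\tag{20}$$
In particular, $L_\beta(0)=\chi(t_0)+\varepsilon\phi_0(t_0)+\beta t_0(1-t_0)$ for some $t_0\in(-\beta,0)$. This is $O(\beta^2)$, because $\chi$ and $\phi_0$ vanish to second order at $0$.

Now fix $\beta\in(0,\gamma/4]$ so small that all the preceding requirements hold and
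$$L_\beta(0)\ge-\beta/8.\tag{21}$$

We need two more bounds on $L_\beta$. First, $L_\beta(v)\le h_v(0)\le0$ for $v\ge0$. Second, $L_\beta\ge L_0-\beta$, and $L_\beta$ is $2$-Lipschitz in $v$ by Lemma 8(i). Hence Lemma 8(iii) gives
$$E\le e^{\lambda(\beta+2(s-v_*))}\,e^{\lambda L_\beta(v)}\qquad\text{on }\Omega_s.\tag{22}$$

By (20), every $v\in[0,v_2]$ equals $U(t)$ for some $t\in(-\beta,1+b)$, and there $p_{m'}(t)\ge\beta$. If $v>v_1$, then $t>1+3\beta$, so $p_m(t)\le-\beta$. Lemma 8(ii) now gives, for large $n$,
$$\begin{aligned}
f_{m'}&\ge\lambda^{-1}e^{\lambda L_\beta(v)}&&\text{on }\Omega_{v_2},\\
-f_m&\ge\lambda^{-1}e^{\lambda L_\beta(v)}&&\text{on }\Omega_{v_2}\setminus\Omega_{v_1},\\
f_m&\le1&&\text{on }\Omega_{v_1}.
\end{aligned}\tag{23}$$

### Step 4. Conclusion

Let
$$S=\int_{\Omega_{v_2}}f_{m'}\,dm'+\int_{\Omega_{v_2}\setminus\Omega_{v_1}}(-f_m)\,dm.$$
Both integrands are positive, and $S$ is finite. By (18), (19) and (23),
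$$S\le m(\Omega_{v_1})+3e^{(2\eta-\gamma)\lambda}N_s.$$
By (22), (23) and $E\le1$,
$$N_s\le m(\Omega_{v_1})+\lambda\,e^{\lambda(\beta+2(s-v_*))}S.$$
Combining these inequalities,
$$S\le(1+3e^{-\gamma\lambda/2})\,m(\Omega_{v_1})+3\lambda e^{-\gamma\lambda/4}S.$$
So $S\le2m(\Omega_{v_1})$ for large $n$.

On the unit ball $B_1$ we have $v\le\pi/\lambda$. There (21), (23) and the Lipschitz bound give $f_{m'}\ge\lambda^{-1}e^{-2\pi}e^{-\beta\lambda/8}$. Hence, for large $n$,
$$m'(B_1)\le e^{\beta\lambda/4}\,m(\Omega_{v_1}).$$
This is the assertion of Theorem 2, with
$$D=e^{\beta/8},\qquad r=\frac{\sqrt{1-\beta/2}}{\pi},\qquad\pi Dr\le e^{-\beta/8}<1.$$
Theorem 1 follows by Section 2. ∎
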